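\documentclass[11pt,twoside,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title{Multisingularities of generic maps and the regularity of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: Primary 57R45, 14N05; Secondary 58K40, 13B22, 13D02.}
\footnotetext{\emph{Keywords and phrases}: Multisingularity, generic projection, integral closure, Castelnuovo--Mumford regularity.}

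\begin{abstract}
Outside the nice dimensions the multisingularities of generic maps cannot be listed. We show that they still obey a sharp inequality, and that it also holds for general linear projections of smooth complex projective varieties. As corollaries we prove the conjecture of Beheshti and Eisenbud on the fibres of such projections, and the Eisenbud--Goto regularity bound for smooth varieties of every dimension, up to an additive constant that depends only on the dimension.
\end{abstract}

\section{Introduction}

The global theory of singular maps starts from a list of multisingularities. The classifying spaces of \cite{RSz} and \cite{Sz}, whose two constructions were connected by Sz\H ucs and Terpai \cite{SzT}, contain one block for each item on the list. For maps of $n$-manifolds to $(n+k)$-manifolds with $n$ large there is no such list, since generic maps are unstable and their local algebras have moduli. One would still like to know how complicated a multisingularity of a generic map can be. For linear projections the same question is an old obstacle in projective geometry.

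We measure a germ by the \emph{Loewy length} of its local algebra, the least $\ell$ for which the $\ell$th power of the maximal ideal vanishes. The main result (Theorem \ref{thm:main}) says that the Loewy lengths $\ell_1,\dots,\ell_s$ at the preimages of any one point satisfy
\begin{equation}\label{eq:main}\tag{$\star$}
\sum_{i=1}^s\bigl((k+1)\ell_i-1\bigr)\le n+k .
\end{equation}
The left-hand side is the codimension of the Morin multisingularity with these Loewy lengths, so the inequality is sharp. It holds for generic smooth maps. It also holds for the general projection to $\PP^{n+k}$ of any smooth $n$-dimensional variety $X\subset\PP^N$ over $\C$, and there it has two consequences.
\begin{itemize}
\item For $k\ge1$ every fibre has Castelnuovo--Mumford regularity at most $n/k+1$ (Theorem \ref{thm:fibres}). This was conjectured by Beheshti and Eisenbud \cite{BE}.
\item If $X$ is connected and nondegenerate, then
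$$\reg X\le \deg X-\operatorname{codim}X+1+C(n),$$
with an explicit constant $C(n)$ (Theorem \ref{thm:reg}).
\end{itemize}

Mather \cite{Mather} proved that general projections are transverse to all modular strata. This describes the fibres in the nice dimensions, where they have length at most $n/k+1$. Related bounds for collinear fibres are due to Ran \cite{Ran} and Gruson--Peskine \cite{GP}. Lazarsfeld observed that in high dimensions the length can be exponential in $\sqrt n$ \cite[\S7.2]{PAG}. Beheshti and Eisenbud bounded a deformation-theoretic substitute for the length by $n/k+1$. We know of no earlier bound, valid for all $n$ and depending only on $n$, for the length or the regularity of the fibres.

Eisenbud and Goto \cite{EG} conjectured the second inequality with $C(n)=0$. This is true for curves \cite{GLP} and smooth surfaces \cite{Laz}, and false for singular varieties \cite{MP}. For smooth varieties, bounds with an additive error were obtained from Mather's classification by Kwak \cite{Kwak} for $n\le6$, and by Chiantini, Chiarli and Greco \cite{CCG} for $n\le14$. In the bounds known to us for arbitrary $n$, the degree is multiplied by a factor comparable to the dimension or the codimension \cite{BEL}, \cite{KP}.

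The proof of \eqref{eq:main} has three steps.
\begin{enumerate}[1)]
\item Local algebra. The Loewy length of an ideal is at most the colength of its integral closure. We deduce this from Skoda's theorem.
\item Deformations. The first-order deformations that keep the singularity lie in a \emph{submodule} whose colength is large compared with that of the integral closure. We find it by differentiating along curves, in the spirit of Teissier \cite{Te}.
\item The global level. Deformations by linear forms are too few for a transversality argument. They do suffice to test a submodule; this idea is Mather's, and it is also used in \cite{BE}.
\end{enumerate}

\section{Details of the local invariants}

Throughout, $n\ge1$, $k\ge0$ and $p=n+k$.

\subsection{The Loewy length}\label{sec:loewy}

Let $K$ be a field of characteristic zero, and let $\m$ be the maximal ideal of $R=K[[x_1,\dots,x_n]]$. A \emph{germ} is an element $f=(f_1,\dots,f_p)$ of $\m R^p$. Smooth and holomorphic germs are replaced by their Taylor series. We put
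$$I=(f_1,\dots,f_p),\qquad \ell(f)=\inf\{\ell:\m^\ell\subset I\}.$$
By Nakayama's lemma, $\ell(f)\le\ell$ if and only if $\m^\ell\subset I+\m^{\ell+1}$. This is a condition on the $\ell$-jet. If it holds, all germs with that $\ell$-jet generate the same ideal, so they are contact equivalent.

The Morin singularity $A_{\ell-1}$ has local algebra $K[x]/(x^\ell)$ and Loewy length $\ell$. Its codimension in the source is $(k+1)(\ell-1)$.

\subsection{The integral closure}\label{sec:closure}

Let $K$ be algebraically closed. We call $f$ a \emph{finite algebraic germ} if it is the Taylor series, at a point $o$ and in \'etale coordinates $x_1,\dots,x_n$, of regular functions on a smooth affine variety $U$ whose only common zero is $o$. Ideals of finite colength at $o$ are identified with their completions.

Choose a log resolution $\mu:Y\to U$ of $I$ that is an isomorphism outside $o$, and write $I\OO_Y=\OO_Y(-E)$. The divisor $E$ is a projective scheme. The integral closure of $I$ is $\bar I=\mu_*\OO_Y(-E)$, and we put
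$$L(f)=\dim_K R/\bar I .$$
We use two standard theorems.
\begin{enumerate}[a)]
\item Skoda's theorem \cite[Theorem 9.6.21]{PAG}: $\mu_*\OO_Y(K_{Y/U}-nE)\subset I$.
\item Local vanishing \cite[Theorem 9.4.1]{PAG}: $R^i\mu_*\omega_Y(-jE)=0$ for all $i>0$ and $j\ge0$.
\end{enumerate}

\subsection{Derivations in place of deformations}\label{sec:der}

A derivation $D$ of the field $K$ acts on power series coefficient by coefficient. It does not lower their order. An \emph{arc} is a nonzero element $\gamma$ of $(tK[[t]])^n$. For every arc the chain rule gives
\begin{equation}\label{eq:chain}
D(f\circ\gamma)=(Df)\circ\gamma+df(\gamma)\,D\gamma,
\end{equation}
where $df$ is the Jacobian matrix.

In characteristic zero every derivation of a subfield $K_0\subset K$ extends to $K$. For $z\in K^r$, the vectors $Dz$, where $D$ runs over the derivations vanishing on $K_0$, form a $K$-subspace. Its dimension is the transcendence degree of $K_0(z)$ over $K_0$. These facts let us differentiate at the generic point of a family without choosing a stratification.

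\section{Generic maps and general projections}

We use two notions of genericity. A property holds for \emph{generic} smooth maps $M^n\to P^p$ if it holds on a residual subset of $C^\infty(M,P)$. Thom's multijet transversality theorem reduces such properties to codimension counts for jets. Let $J^\ell$ be the space of polynomial maps $(\C^n,0)\to(\C^p,0)$ of degree at most $\ell$. We shall need the constructible set
$$Z_\ell=\{f\in J^\ell:\ell(f)>\ell\}.$$

Now let $X\subset\PP^N$ be a smooth complex projective variety of dimension $n$. Let $\mathcal P$ be the variety of tuples $(\lambda_0,\dots,\lambda_p)$ of linear forms with no common zero on $X$. Each tuple defines a finite morphism $\pi:X\to\PP^p$, whose fibres have length at most $\deg X$. A property holds for the \emph{general} projection if it holds on a nonempty Zariski open subset of $\mathcal P$. Linear forms need not separate higher jets or multijets, so Thom's theorem does not apply here.

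A coherent sheaf $\mathcal G$ on a projective space is \emph{$m$-regular} if $H^i(\mathcal G(m-i))=0$ for all $i>0$. For a subscheme $Z$, we write $\reg Z$ for the least $m$ such that its ideal sheaf is $m$-regular. A finite scheme has $\reg Z\le m$, where $m\ge1$, exactly when the forms of degree $m-1$ surject onto $H^0(\OO_Z(m-1))$.

\section{Formulation of the result}

We split the argument into five claims, which are proved in the next section. In the first three, $f$ is a finite algebraic germ over an algebraically closed field of characteristic zero.

The first claim lets us replace the ideal by its integral closure.

\begin{claim}\label{cl:loewy}
$\ell(f)\le L(f)$.
\end{claim}

Equality holds both for Morin germs and for $(x_1^2,\dots,x_n^2)$. The lengths of the local algebras of the latter germs are $2^n$, while $L=n+1$.

Next, the integral closure can be recognised on a single curve. This is a form of the specialization theorem of Itoh \cite{Itoh} and Hong--Ulrich \cite{HU}; we give a short proof of the version we need. For an arc $\gamma$, let $m_\gamma$ be the least order of the series $f_j\circ\gamma$.

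\begin{claim}\label{cl:curve}
There are a matrix $A\in GL_p(\Q)$ and a finite set $\Gamma$ of arcs, with all $m_\gamma$ finite, such that:
\begin{enumerate}[a)]
\item the first $n-1$ components of $Af$ vanish on each $\gamma\in\Gamma$, and their Jacobian matrix along $\gamma$ has rank $n-1$ over $K((t))$;
\item if $h\in R$ and $h\circ\gamma\in(t^{m_\gamma})$ for all $\gamma\in\Gamma$, then $h\in\bar I$.
\end{enumerate}
\end{claim}

These arcs give the submodule of step 2).

\begin{claim}\label{cl:module}
There is a submodule $M_0\subset\m R^p$ such that:
\begin{enumerate}[a)]
\item $Df\in M_0$ for every derivation $D$ of $K$;
\item if $\varphi\in M_0$ and the first $n-1$ components of $A\varphi$ are zero, then its other $k+1$ components lie in $\bar I$;
\item $M=M_0+\sum_jK\,\partial f/\partial x_j$ is a submodule of $R^p$, and
$$\dim_KR^p/M\ge(k+1)L(f)-1.$$
\end{enumerate}
\end{claim}

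The last two claims apply this module to the two kinds of genericity.

\begin{claim}\label{cl:jets}
The codimension of $Z_\ell$ in $J^\ell$ is $(k+1)\ell$.
\end{claim}

Tougeron \cite{To} showed that the codimension of such sets of insufficient jets tends to infinity with $\ell$. Claim \ref{cl:jets} gives the exact value for $Z_\ell$.

\begin{claim}\label{cl:proj}
Let $K\supset\C$ be algebraically closed, and let $\pi\in\mathcal P(K)$ have coefficients $a=(a_{j\alpha})$ that are algebraically independent over $\C$. Let $y\in\PP^p(K)$ have transcendence degree $\delta$ over $\C(a)$. If $f^{(1)},\dots,f^{(s)}$ are the germs of $\pi$ at distinct points of $\pi^{-1}(y)$, then
$$\sum_{i=1}^s\bigl((k+1)L(f^{(i)})-1\bigr)\le p-\delta .$$
\end{claim}

Together the claims give our main result. For positive integers $\ell_1,\dots,\ell_s$ put $w=\sum_i((k+1)\ell_i-1)$.

\begin{theorem}\label{thm:main}
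Consider a generic smooth map $M^n\to P^{n+k}$, or the general projection $X\to\PP^{n+k}$ of a smooth complex projective variety of dimension $n$. For all $\ell_1,\dots,\ell_s$, the points of the target that have $s$ distinct preimages with Loewy lengths at least $\ell_1,\dots,\ell_s$ form a set of codimension at least $w$. In particular, this set is empty if $w>n+k$, and \eqref{eq:main} holds at every point.
\end{theorem}

In the smooth case, codimension at least $w$ means that the set is covered by the images of countably many smooth maps from manifolds of dimension at most $p-w$.

\section{Proofs of the Claims}

\subsection{Proof of Claim \ref{cl:loewy}}

Put $L=L(f)$. In characteristic zero the $L$th powers of linear forms span all forms of degree $L$. Since we may change the coordinates linearly, it is enough to show that $x_1^L\in I$.

Let $S$ be the discrete valuation ring $K[x_1]_{(x_1)}$, and consider the free $S$-module
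$$\Lambda=S\oplus Sx_2\oplus\dots\oplus Sx_n\subset\OO_{U,o}.$$
The quotient $\Lambda/(\Lambda\cap\bar I)$ embeds in $R/\bar I$, so its dimension $L'$ is at most $L$. Hence $\Lambda\cap\bar I$ has a basis
$$h_i=b_{i1}+b_{i2}x_2+\dots+b_{in}x_n\qquad(1\le i\le n,\ b_{ij}\in S),$$
and $\det(b_{ij})$ is a unit times $x_1^{L'}$. Modulo $dx_1$ we have $dh_i\equiv\sum_{j\ge2}b_{ij}\,dx_j$. Replacing the first column of $(b_{ij})$ by $(h_i)$ does not change the determinant. Expanding along that column gives
\begin{equation}\label{eq:det}
\sum_{i=1}^n(-1)^{i-1}h_i\,dx_1\wedge dh_1\wedge\dots\wedge\widehat{dh_i}\wedge\dots\wedge dh_n=\det(b_{ij})\,dx_1\wedge\dots\wedge dx_n .
\end{equation}

Let $F$ be an irreducible component of $E$, with valuation $v$. Let $m$ and $\kappa$ be its multiplicities in $E$ and in $K_{Y/U}$. Then $v(h_i)\ge m$ and $v(x_1)\ge1$. Each term on the left of \eqref{eq:det} is $x_1h_1\cdots h_n$ times a wedge product of logarithmic differentials $dg/g$. Such a wedge product has at most a simple pole along $F$. Comparing the orders of the two sides along $F$ we get
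$$L'v(x_1)+\kappa\ \ge\ v(x_1)+nm-1\ \ge\ nm .$$
This holds for every $F$, so $x_1^{L'}\in\mu_*\OO_Y(K_{Y/U}-nE)$. By Skoda's theorem $x_1^{L'}\in I$. \qed

\subsection{Proof of Claim \ref{cl:curve}}

The functions $f_j$, viewed as sections of $\OO_Y(-E)$, generate this line bundle. By Bertini's theorem, $n-1$ general linear combinations $g_1,\dots,g_{n-1}$ of them vanish on a smooth curve $C\subset Y$ that meets $E$ in a finite scheme. Rational matrices are Zariski dense, so we can take the $g_i$ to be the first components of $Af$ for some $A\in GL_p(\Q)$.

A local parameter of $C$ at a point of $C\cap E$ defines an arc $\gamma$. Let $\Gamma$ be the set of these arcs. The length of $C\cap E$ at the point is $m_\gamma$. Outside $E$ the map $\mu$ is an isomorphism and the functions $g_i$ cut out $C$ transversally. This proves a).

For b) we may assume that $h$ is a polynomial, because $I$ contains a power of $\m$. The hypothesis says that $\mu^*h|_E$ is a section of the ideal sheaf $\mathcal I\subset\OO_E$ of $C\cap E$. We show that $H^0(\mathcal I)=0$. It then follows that $\mu^*h$ vanishes on $E$, that is, $h\in\bar I$.

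The scheme $E$ is Gorenstein of dimension $n-1$, so the $g_i$ form a regular sequence at its points in $C$. The Koszul complex is therefore a resolution
$$0\to\mathcal K_{n-1}\to\dots\to\mathcal K_1\to\mathcal I\to0,$$
in which $\mathcal K_j$ is a direct sum of copies of $\OO_E(jE)$. It suffices to show that $H^{j-1}(\OO_E(jE))=0$ for $1\le j\le n-1$. By Serre duality this group is dual to $H^{n-j}(\omega_E(-jE))$. Adjunction gives the exact sequence
$$0\to\omega_Y(-jE)\to\omega_Y(-(j-1)E)\to\omega_E(-jE)\to0 .$$
By local vanishing the first two sheaves have no higher direct images. Hence the third has no higher cohomology, and $n-j\ge1$. \qed

\subsection{Proof of Claim \ref{cl:module}}

Derivations vanish on $\Q$, so we may replace $f$ by $Af$ and assume that $A$ is the identity. For $\gamma\in\Gamma$ let $e_\gamma$ be the least order of a component of $\gamma$. Define $M_0$ to be the set of those $\varphi\in\m R^p$ with the following property: for every $\gamma\in\Gamma$ there is a $\xi\in t^{e_\gamma}K[[t]]^n$ such that
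\begin{equation}\label{eq:M}
\varphi\circ\gamma+df(\gamma)\,\xi\ \in\ 0^{\oplus(n-1)}\oplus(t^{m_\gamma})^{\oplus(k+1)} .
\end{equation}
This set is a submodule.

The vector $f\circ\gamma$ belongs to the right-hand side of \eqref{eq:M}, and so does $D(f\circ\gamma)$. By \eqref{eq:chain}, the choice $\xi=D\gamma$ shows that $Df\in M_0$. This is a).

Suppose that $\varphi\in M_0$ and $\varphi_1=\dots=\varphi_{n-1}=0$. Then $\xi$ is in the kernel of the first $n-1$ rows of $df(\gamma)$. By Claim \ref{cl:curve} a), this kernel is spanned over $K((t))$ by $\gamma'=d\gamma/dt$. The order of $\gamma'$ is exactly $e_\gamma-1$, so $\xi=u\gamma'$ with $u\in tK[[t]]$. Therefore
$$df_j(\gamma)\,\xi=u\cdot(f_j\circ\gamma)'\in(t^{m_\gamma})$$
for every $j$. Now \eqref{eq:M} gives $\varphi_j\circ\gamma\in(t^{m_\gamma})$ for all $\gamma\in\Gamma$, and Claim \ref{cl:curve} b) gives $\varphi_j\in\bar I$. This is b).

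If $h\in\m$, then $h\,\partial f/\partial x_j\in M_0$: take for $\xi$ the $j$th basis vector multiplied by $-h\circ\gamma$. Hence $M$ is a submodule. By b) we have $\dim\m R^p/M_0\ge(k+1)(L(f)-1)$. Since $\dim M/M_0\le n$,
$$\dim R^p/M\ge p+(k+1)(L(f)-1)-n=(k+1)L(f)-1. \qed$$

\subsection{Proof of Claim \ref{cl:jets}}

The set $Z_\ell$ contains the jets of the Morin germs $A_\ell$, so its codimension is at most $(k+1)\ell$.

Let $Z$ be an irreducible component of the closure of $Z_\ell$. Let $K$ be the algebraic closure of $\C(Z)$, and let $f_0\in Z_\ell(K)$ be the generic point of $Z$. Put
$$f=f_0+(x_1^{\ell+1},\dots,x_n^{\ell+1},0,\dots,0).$$
The leading forms of the first $n$ components have no nontrivial common zero, so $f$ has finitely many zeros. Thus $f$ is a finite algebraic germ. Its $\ell$-jet is $f_0$, so $L(f)\ge\ell(f)\ge\ell+1$ by Claim \ref{cl:loewy}.

The chain of ideals $\bar I+\m^j$ decreases strictly until it reaches $\bar I$. Hence $\dim\m/(\bar I+\m^{\ell+1})\ge\ell$. So there is an $\ell$-dimensional space $V\subset\m$ of polynomials of degree at most $\ell$ with $V\cap\bar I=0$.

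The vectors $Df=Df_0$, for derivations $D$ of $K$ over $\C$, form a subspace $T\subset J^\ell\otimes K$ of dimension $\dim Z$. By Claim \ref{cl:module} a) and b), the space $AT$ meets $0^{\oplus(n-1)}\oplus V^{\oplus(k+1)}$ only in zero. Hence $Z$ has codimension at least $(k+1)\ell$. \qed

\subsection{Proof of Claim \ref{cl:proj}}

Let $o_1,\dots,o_s$ be the given points of the fibre. We may assume that $y=(1:y_1:\dots:y_p)$. After a change of coordinates over $\C$, we may also assume that the homogeneous coordinate $z_0$ vanishes at no $o_i$. Put $z_0=1$ and $\lambda_j=\sum_{\alpha=0}^Na_{j\alpha}z_\alpha$. The function $\lambda_0$ is a unit at each $o_i$, and the fibre is defined by
$$f=(\lambda_j-y_j\lambda_0)_{1\le j\le p}=\sum_{\alpha=0}^N c_\alpha z_\alpha,\qquad c_\alpha\in K^p .$$
For a derivation $D$ of $K$ over $\C$, put $f^D=\sum_\alpha(Dc_\alpha)z_\alpha$.

Fix $i$. Among the $z_\alpha$ choose \'etale coordinates $u_1,\dots,u_n$ at $o_i$, and put $x_j=u_j-u_j(o_i)$. Denote Taylor expansion at $o_i$ by a hat, and let $R_i$ be the completed local ring. Let $M_i\subset R_i^p$ be the module $M$ of Claim \ref{cl:module} for the germ $\hat f$. The ideal of $\hat f$ is that of $f^{(i)}$.

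The Taylor coefficients of $z_\alpha$ are the values at $o_i$ of functions defined over $\C$. Any such function $g$ satisfies
$$D(g(o_i))=\sum_j\frac{\partial g}{\partial u_j}(o_i)\,D(u_j(o_i)).$$
It follows that
$$D\hat f=\widehat{f^D}+\sum_jD(u_j(o_i))\,\frac{\partial\hat f}{\partial x_j}.$$
By Claim \ref{cl:module}, $\widehat{f^D}\in M_i$. This holds for every $i$, so
\begin{equation}\label{eq:zero}\tag{$\dag$}
f^D\ \text{ has zero image in }\ Q=\bigoplus_{i=1}^sR_i^p/M_i .
\end{equation}

Let $\varepsilon_1,\dots,\varepsilon_p$ be the standard basis of $K^p$. Let $W\subset Q$ be the $K$-span of the images of the vectors $\lambda_0\varepsilon_j$. We apply \eqref{eq:zero} to two kinds of derivations.

If $D$ vanishes on $\C(a)$, then $f^D=-\lambda_0\,Dy$. These vectors $Dy$ form a space of dimension $\delta$. Hence $\dim W\le p-\delta$.

If $D$ extends $\partial/\partial a_{j\alpha}$, where $j\ge1$, then $f^D=z_\alpha\varepsilon_j-\lambda_0\,Dy$. Hence the image of $z_\alpha\varepsilon_j=(z_\alpha/\lambda_0)\cdot\lambda_0\varepsilon_j$ lies in $W$. So $W$ is stable under multiplication by all the functions $z_\alpha/\lambda_0$.

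These functions generate the coordinate ring of the affine variety $X_K\cap\{\lambda_0\ne0\}$. That ring surjects onto $\prod_iR_i/\m_i^r$ for every $r$, and the vectors $\lambda_0\varepsilon_j$ form a basis of each $R_i^p$. Therefore $W$ surjects onto $\bigoplus_iR_i^p/(M_i+\m_i^rR_i^p)$ for every $r$. The dimensions of these quotients are bounded by $\dim W$, so they stabilize. By Nakayama's lemma the stable quotient is $Q$. Thus $\dim Q\le p-\delta$, and Claim \ref{cl:module} c) finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Consider smooth maps first. The real points of $Z_\ell$ form a semialgebraic set that is invariant under changes of coordinates. By Claim \ref{cl:jets} it is a finite union of invariant submanifolds of codimension at least $(k+1)\ell$. Apply multijet transversality to these submanifolds. For a generic map, the $s$-tuples of distinct points with a common image and Loewy lengths at least $\ell_1,\dots,\ell_s$ form a union of manifolds of dimension at most
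$$sn-(s-1)p-\sum_i(k+1)(\ell_i-1)=p-w .$$
There are countably many tuples $(\ell_i)$, so these conditions hold simultaneously on a residual set.

For projections, only the finitely many tuples with $\sum\ell_i\le\deg X$ can occur. Fix one. The pairs $(\pi,y)$ for which $y$ has preimages of the required kind form a constructible subset of $\mathcal P\times\PP^p$. Write it as a finite union of irreducible locally closed subsets. Those that do not dominate $\mathcal P$ are avoided by the general $\pi$. Suppose that one of them dominates $\mathcal P$, with general fibre of dimension $\delta$. Its generic point, over the algebraic closure of its function field, satisfies the hypothesis of Claim \ref{cl:proj}. Together with Claim \ref{cl:loewy} this gives $w\le p-\delta$. \qed

\section{Applications}

The case $s=1$ of Theorem \ref{thm:main}, combined with section \ref{sec:loewy}, gives a uniform order of determinacy.

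\begin{cor}
Every germ of a generic smooth map $M^n\to P^{n+k}$, and every germ of a general projection $X^n\to\PP^{n+k}$, is determined up to contact equivalence by its jet of order $\lfloor n/(k+1)\rfloor+1$. \qed
\end{cor}

The stable Morin germs show that this order cannot be lowered for smooth maps.

\begin{remark}
A stable multisingularity persists under perturbation, so Theorem \ref{thm:main} applies to it. Hence, in the glueing construction recalled in \cite{SzT}, the block of a multisingularity with Loewy lengths $\ell_i$ is a disc bundle of rank at least $w$. The Morin block with these lengths has rank exactly $w$. In particular, adding a block with these lengths to $\tau$ does not change ${\rm Cob}_\tau(P)$ when $\dim P\le w-2$.
\end{remark}

The next theorem contains the conjecture of Beheshti and Eisenbud.

\begin{theorem}\label{thm:fibres}
Let $X\subset\PP^N$ be a smooth complex projective variety of dimension $n$, and let $k\ge1$. Let $Z$ be any nonempty fibre of a general projection $X\to\PP^{n+k}$, with Loewy lengths $\ell_1,\dots,\ell_s$ at its points. Then
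$$\reg Z\le\sum_i\ell_i\le\frac nk+1-\frac1k\sum_i(\ell_i-1),\qquad \operatorname{length}Z\le\Bigl(\frac nk+1\Bigr)^{\sqrt n}.$$
In particular $\reg Z\le n/k+1$, and equality is possible only if $Z$ is reduced.
\end{theorem}

\begin{proof}
The upper bound for $\sum\ell_i$ is a rearrangement of \eqref{eq:main}.

Let $o_1,\dots,o_s$ be the points of $Z$, and work in an affine chart containing them. Fix $i$. For each $j\ne i$ choose an affine linear function that vanishes at $o_j$ but not at $o_i$, and raise it to the power $\ell_j$. The product of these powers is a unit in $\OO_{Z,o_i}$ and is zero in the other local rings of $Z$. Polynomials of degree less than $\ell_i$ span $\OO_{Z,o_i}$. Hence polynomials of degree less than $\sum\ell_j$ span $H^0(\OO_Z)$, which means that $\reg Z\le\sum\ell_j$.

The embedding dimension $r_i$ of $Z$ at $o_i$ is the corank of $d\pi$ there. At a fixed point of $X$, the condition that $d\pi$ has corank at least $r$ has codimension $r(r+k)$ in $\mathcal P$. So a general projection has $r_i(r_i+k)\le n$. The length of $\OO_{Z,o_i}$ is then at most $\ell_i^{r_i}\le\ell_i^{\sqrt n}$, and $\sum\ell_i^{\sqrt n}\le(\sum\ell_i)^{\sqrt n}$.
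\end{proof}

\begin{theorem}\label{thm:reg}
Let $X\subset\PP^N$ be a smooth connected nondegenerate complex projective variety of dimension $n\ge1$, degree $d$ and codimension $e\ge1$. Then
$$\reg X\le d-e+1+\binom{n-1}{2}\Bigl((n+1)^{\sqrt n}+n\Bigr).$$
\end{theorem}

\begin{proof}
The passage from the fibres to $X$ is Lazarsfeld's method \cite{Laz}, in the form used by Kwak \cite{Kwak}. The new input is Theorem \ref{thm:fibres}. We include the details.

Let $\pi:X\to\PP^{n+1}$ be a general projection, given by $\lambda_0,\dots,\lambda_{n+1}$. Let $V$ be a complement to their span in the space of linear forms, so that $\dim V=e-1$. The fibre $Z_y$ over a point $y$ lies in an affine space with coordinates $V/\lambda$, where $\lambda$ is any $\lambda_j$ that is nonzero at $y$. Filter $H^0(\OO_{Z_y})$ by the degree in these coordinates. Its $j$th graded piece $G_j(y)$ is a quotient of $S^jV$. By Theorem \ref{thm:fibres},
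$$G_j(y)=0\ \text{ for } j>n,\qquad \dim G_j(y)\le b:=\bigl\lfloor(n+1)^{\sqrt n}\bigr\rfloor .$$

For a fixed $y$, the $(b+n)$-tuples in $S^jV$ that fail to span $G_j(y)$ form a set of codimension at least $n+1$. The failure is a constructible condition on the tuple and on $y$, and $\dim\pi(X)=n$. So a general tuple spans $G_j(y)$ for all $y\in\pi(X)$. For $3\le j\le n$ let $V_j\subset S^jV$ be the span of such a tuple. For $j\le2$ put $V_j=S^jV$. By Nakayama's lemma we obtain an exact sequence on $\PP^{n+1}$:
\begin{equation}\label{eq:res}
0\to\mathcal E\to\mathcal F=\bigoplus_jV_j\otimes\OO(-j)\to\pi_*\OO_X\to0 .
\end{equation}
The sheaf $\pi_*\OO_X$ is Cohen--Macaulay of codimension one and has first Chern class $d$. Hence $\mathcal E$ is locally free of rank $\rho=\sum\dim V_j$, and
$$\det\mathcal E=\OO\Bigl(-d-\sum_jj\dim V_j\Bigr).$$

We claim that $H^j(\mathcal E(1-j))=0$ for $0\le j\le n$. For $j=0$ this holds because $X$ is nondegenerate, and for $j=1$ because $X$ is connected. For $2\le j\le n$ the group is a quotient of $H^{j-1}(\OO_X(1-j))$, which is zero by Kodaira's vanishing theorem. By Serre duality these vanishings say that $\mathcal E^*$ is $(-2)$-regular.

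In characteristic zero the $q$th exterior power of an $r$-regular vector bundle on a projective space is $qr$-regular \cite[\S1.8]{PAG}. Since $\mathcal E\cong\Lambda^{\rho-1}\mathcal E^*\otimes\det\mathcal E$, the bundle $\mathcal E$ is $m$-regular for
$$m=-2(\rho-1)+d+\sum_jj\dim V_j=d-e+1+\sum_{j=3}^n(j-2)\dim V_j .$$

From $H^1(\mathcal E(m-1))=0$ and \eqref{eq:res}, every section of $\OO_X(m-1)$ comes from a form of degree $m-1$ on $\PP^N$. For $1\le i\le n$ we have $H^i(\mathcal F(m-1-i))=0$. So $H^i(\OO_X(m-1-i))$ embeds in $H^{i+1}(\mathcal E(m-1-i))=0$. Therefore $\reg X\le m$. Finally $\dim V_j\le b+n$ for $j\ge3$, and $\sum_{j=3}^n(j-2)=\binom{n-1}2$.
\end{proof}

\begin{remark}
The error term vanishes for $n\le2$, where we recover the known sharp bounds for smooth curves and surfaces. For every $n$ the coefficient of $d$ is optimal, as hypersurfaces show. We do not prove that the error term can be removed for $n\ge3$, which is what the Eisenbud--Goto conjecture for smooth varieties asserts.
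\end{remark}

\end{document}
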